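\documentclass[11pt, reqno]{amsart}

\usepackage[top=3.75cm, bottom=3cm, left=3cm, right=3cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GPK}{GPK\textsuperscript{3}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bL}{\mathbf{L}}
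\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\hT}{\widehat{\mathrm{T}}}

\begin{document}

\title[Birationality and parallel transport]{Birationality and parallel transport for intersections of two Grassmannians in $\bP^9$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth intersection $X$ of two copies of $\Gr(2,5)$ in $\bP^9$ has a dual threefold $Y$,
which is known to be non-birational to $X$ for a general choice of the two copies.
We decide the birationality of $X$ and $Y$ for every smooth $X$. The birational pairs are given by
five explicit matrix equations, and form a locus of codimension exactly $21$ in moduli.
We then prove that $X$ can always be deformed to $Y$ along a path whose parallel transport is an
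isomorphism of Hodge structures. This answers a question of Ottem and Rennemo, and shows that the
analogue of Verbitsky's Torelli theorem fails for Calabi--Yau threefolds.
Finally, we show that $[X]-[Y]$ is annihilated by the first power of the class of the affine line
in the Grothendieck ring of varieties, which is optimal.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}
\label{section-intro}

We work over $\bC$. Put $V = \bC^5$ and $W = \wedge^2 V$, and write $\Gr \subset \bP(W)$ for the
Grassmannian $\Gr(2,V)$. The basis $e_i \wedge e_j$, $i<j$, identifies $W$ with its dual,
and under this identification $\Gr$ is its own projective dual.
The stabilizer of $\Gr$ in $\GL(W)$ is the group
\begin{equation*}
H = \{ \wedge^2 k \mid k \in \GL(V) \},
\end{equation*}
which contains the scalars and is closed under transposition.
To $g \in \GL(W)$ we attach the two intersections
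\begin{equation*}
X_g = \Gr \cap g^{-1}\Gr, \qquad Y_g = \Gr \cap g^{T}\Gr \cong X_{g^T}.
\end{equation*}
The Grassmannians defining $Y_g$ are the projective duals of those defining $X_g$.
Let $U \subset \GL(W)$ be the open set where $X_g$ is a smooth threefold.
For $g \in U$ both $X_g$ and $Y_g$ are Calabi--Yau threefolds with $h^{1,1}=1$ and $h^{2,1}=51$.
Following Borisov, C\u{a}ld\u{a}raru, and Perry~\cite{BCP}, we call them \emph{{\GPK} threefolds},
and say that they are \emph{double mirrors} of each other. They are derived equivalent~\cite{KP,JLX}.
Their isomorphism classes depend only on the double coset $HgH$.
We denote by $N$ the coarse moduli space of {\GPK} threefolds constructed in~\cite{BCP};
it is separated and irreducible of dimension $51$.

Our starting point is the following result.

\begin{theorem}[{\cite[Theorem 1.2]{BCP}, \cite[Theorem 4.1]{OR}}]
\label{theorem-known}
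For general $g$, the threefolds $X_g$ and $Y_g$ are not birational.
\end{theorem}

Generic statements of the same kind have since been proved for a boundary divisor of this
family~\cite{KR} and for families of higher dimension~\cite{manivel,rampazzo}.
Our first theorem removes the genericity hypothesis from Theorem~\ref{theorem-known}.
To state it, we define four elements of $\GL(V)$:
\begin{alignat*}{2}
c_1 & = I_3 \oplus \begin{pmatrix} 0 & 1 \\ -1 & 0 \end{pmatrix}, \qquad &
c_2 & = I_1 \oplus \begin{pmatrix} 0 & 1 \\ -1 & 0 \end{pmatrix} \oplus
\begin{pmatrix} 0 & 1 \\ i & 0 \end{pmatrix}, \\
d_1 & = \diag(1,1,1,-1,-1), \qquad & d_2 & = \diag(1,-1,-1,-i,i).
\end{alignat*}

\begin{theorem}
\label{theorem-birational}
Let $g \in U$. Then $X_g$ and $Y_g$ are birational if and only if the double coset $HgH$
contains a matrix $m$ satisfying one of the following equations:
\begin{enumerate}[label=\textup{(\roman*)}]
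\item \label{form-1} $m^T = m$;
\item \label{form-2} $m^T m = 1$;
\item \label{form-3} $m^T (\wedge^2 c_1)\, m = \wedge^2 c_1$;
\item \label{form-4} $m^T = m \,(\wedge^2 d_2)$;
\item \label{form-5} $m^T (\wedge^2 c_2)\, m = \wedge^2 c_2$.
\end{enumerate}
In the last three cases $X_g$ has a nontrivial automorphism.
\end{theorem}

\begin{corollary}
\label{corollary-codimension}
The {\GPK} threefolds which are birational to their double mirror form a closed subset of $N$
of codimension exactly $21$. One of its irreducible components has dimension $30$ and is the
closure of the locus given by symmetric matrices. All the others have dimension at most $25$.
\end{corollary}

The proof is free of computer calculations. A birational map $X_g \dashrightarrow Y_g$ produces a
bilinear form on $W$, whose failure to be symmetric is measured by an automorphism of $X_g$.
We arrange for this automorphism to have order a power of $2$, and then determine it from the
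transversality of the two Grassmannians along its fixed locus.

\subsection{The marked Torelli problem}

The derived equivalence induces an isomorphism of polarized Hodge structures
$\rH^3(X_g,\bZ) \cong \rH^3(Y_g,\bZ)$, see~\cite[Proposition 2.1]{OR}.
For this reason Theorem~\ref{theorem-known} disproves the birational Torelli statement for
Calabi--Yau threefolds; the biregular statement had been disproved by Szendr\H{o}i~\cite{szendroi}.

The unmarked birational Torelli statement is false for hyperk\"ahler manifolds too.
There it is repaired by Verbitsky's theorem~\cite{verbitsky}, which gives birationality as soon as the
Hodge isometry is a parallel transport operator.
With a similar repair for threefolds in mind, Ottem and Rennemo raised the following question.

\begin{question}[{\cite[\S1.3]{OR}}]
\label{question-OR}
Is the isomorphism $\rH^3(X_g,\bZ) \cong \rH^3(Y_g,\bZ)$ the parallel transport along a
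deformation of $X_g$ to $Y_g$?
\end{question}

We show that the answer is yes.

\begin{theorem}
\label{theorem-transport}
For every $g \in U$ there is a path in $U$ from $g$ to $g^T$ whose parallel transport
\begin{equation*}
\rH^*(X_g,\bZ) \to \rH^*(X_{g^T},\bZ) = \rH^*(Y_g,\bZ)
\end{equation*}
is an isomorphism of Hodge structures. If $g$ is very general, every isomorphism of polarized
Hodge structures $\rH^3(X_g,\bZ) \to \rH^3(Y_g,\bZ)$ is obtained in this way.
\end{theorem}

Trivializing the family differentiably over the path, and using
Corollary~\ref{corollary-codimension}, we obtain the following.

\begin{corollary}
\label{corollary-marked}
Let $X$ be any {\GPK} threefold outside a closed subset of codimension $21$ in $N$.
The manifold underlying $X$ carries a continuous family $(J_t)_{t \in [0,1]}$ of polarized
Calabi--Yau complex structures, starting at the given one, such that $J_0$ and $J_1$
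define the same Hodge decomposition of $\rH^*(X,\bC)$ but are not birational.
In particular, the period map need not be injective, even up to birational equivalence,
on a connected component of the moduli space of marked polarized Calabi--Yau threefolds.
\end{corollary}

Injectivity on such a component is asserted in the preprint~\cite{LST};
Corollary~\ref{corollary-marked} is incompatible with that assertion.

We prove Theorem~\ref{theorem-transport} on the divisor $Q_g \subset \Gr \times \Gr$ cut out by
the bilinear form $g$. There the Hodge isometry is induced by exchanging the two factors, and
so it permutes the vanishing cycles. We exhibit an $E_6$ singularity in the linear system and apply a theorem
of Janssen~\cite{janssen} to see that every isometry which permutes the vanishing cycles is a
monodromy operator. This way of computing a monodromy group is due to Beauville~\cite{beauville}.

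\subsection{The Grothendieck ring of varieties}

Let $\bL \in \rK_0(\Var/\bC)$ be the class of $\bA^1$. It is proved in~\cite[Theorem 1.6]{BCP} that
\begin{equation}
\label{equation-L4}
([X_g]-[Y_g])\,\bL^4 = 0 \quad \text{for all } g \in U.
\end{equation}
For the pairs in the boundary divisor mentioned above, Kapustka and Rampazzo~\cite{KR} obtained
the exponent $2$. The meaning of the least exponent in relations of this kind is discussed
in~\cite{KS}. We compute it for all {\GPK} double mirrors.

\begin{theorem}
\label{theorem-L}
For every $g \in U$ we have
\begin{equation*}
([X_g]-[Y_g])\,\bL = 0,
\end{equation*}
and $[X_g] = [Y_g]$ holds precisely in the cases listed in Theorem~\ref{theorem-birational}.
\end{theorem}

The exponent $1$ was previously known for the threefolds attached to the
$G_2$-Grassmannians~\cite{IMOU}, and for dual quintic curves of genus one over non-closed
fields~\cite{LS}.

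\subsection{What remains open}

The results above concern the pair $X_g, Y_g$. They do not exclude the existence of a third
{\GPK} threefold with the same Hodge structure. The natural converse to
Theorem~\ref{theorem-known}, in the spirit of Voisin's theorem on quintics~\cite{voisin},
would say that the period map of $N$ has degree exactly $2$. We have not been able to prove this.

We also note that equations~\ref{form-1} and~\ref{form-2} have solutions in $U$, by
Lemma~\ref{lemma-symmetric} and~\cite[Lemma 6.2]{BCP}, but we do not decide whether
each of the other three does. None of our statements depends on this.

\subsection{Organization of the paper}

In \S\ref{section-geometry} we relate the smoothness and the cohomology of $X_g$ to those of $Q_g$.
In \S\ref{section-automorphisms} we classify the automorphisms needed for
Theorem~\ref{theorem-birational}, which is proved together with
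Corollary~\ref{corollary-codimension} in \S\ref{section-birational}.
In \S\ref{section-monodromy} we study the monodromy of $Q_g$, and in \S\ref{section-transport}
we deduce Theorem~\ref{theorem-transport}.
Theorem~\ref{theorem-L} is proved in \S\ref{section-L}.

\subsection{Notation}

A square matrix $\beta$ is regarded as the bilinear form $\beta(x,y) = y^T \beta x$.
We often use one letter for a nonzero vector and for the point it spans.
If $x$ is a smooth point of $\Sigma \subset \bP(E)$, then $\hT_x\Sigma \subset E$ is the affine
tangent space. Thus $\hT_x \Gr = P \wedge V$ if $x$ corresponds to the plane $P \subset V$.
The spectrum of an operator is the multiset of its eigenvalues.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Geometry of {\GPK} threefolds}
\label{section-geometry}

In this section we collect the known facts that we need, and then turn to the divisor
\begin{equation*}
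Q_g = \{ (x,y) \in \Gr \times \Gr \mid g(x,y) = 0 \},
\end{equation*}
which is defined for every nonzero matrix $g$. It is the incidence correspondence
of~\cite[\S7]{BCP}. Exchanging the factors gives an isomorphism $s \colon Q_g \to Q_{g^T}$.

\subsection{Isomorphisms}

For $g \in U$ the group $\Pic(X_g)$ is generated by the hyperplane class, whose cube is $25$,
and $\rH^3(X_g,\bZ)$ is torsion free~\cite[\S3]{OR}. In particular
\begin{equation}
\label{equation-no-plane}
X_g \text{ contains no plane.}
\end{equation}
A birational map between {\GPK} threefolds is induced by a projective transformation, and
$\Gr$ and $g^{-1}\Gr$ are the only translates of $\Gr$ containing $X_g$
\cite[Proposition 2.3]{BCP}. Hence $X_g$ and $X_{g'}$ are birational if and only if they are
isomorphic, if and only if $g' \in HgH \cup Hg^{-1}H$. As in~\cite{BCP,OR}, this gives the criterion
\begin{equation}
\label{equation-criterion}
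X_g \text{ is birational to } Y_g \iff g^T \in HgH \cup Hg^{-1}H .
\end{equation}
Finally, by~\cite[Lemma 2.4]{BCP},
\begin{equation}
\label{equation-finite}
(H \cap g^{-1}Hg)/\bC^* \text{ is a finite group acting faithfully on } X_g.
\end{equation}

\subsection{Smoothness}

\begin{lemma}
\label{lemma-smooth}
Let $g \in \GL(W)$. Then $g \in U$ if and only if $Q_g$ is smooth.
\end{lemma}

\begin{proof}
Write $x \perp y$ if $x,y \in \Gr$ and the corresponding planes are orthogonal in $V$.
By~\cite[Lemma 5.3]{BCP}, the hyperplane defined by $y$ is tangent to $\Gr$ at $x$ if and only if
$x \perp y$. So $Q_g$ is singular at $(x,y)$ if and only if $x \perp g^Ty$ and $gx \perp y$.
The same two conditions say that the hyperplane defined by $g^Ty$ is tangent at $x$ to both
$\Gr$ and $g^{-1}\Gr$. Such a pair $(x,y)$ exists if and only if the two Grassmannians are not transverse.
\end{proof}

\begin{lemma}
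\label{lemma-symmetric}
A general symmetric matrix lies in $U$.
\end{lemma}

\begin{proof}
For nonzero $x,y \in W$ there is a symmetric $g$ with $g(x,y) \neq 0$. The divisors $Q_g$ with
$g$ symmetric therefore form a base point free linear system, and we conclude by Bertini's theorem and
Lemma~\ref{lemma-smooth}.
\end{proof}

Skew forms behave in the opposite way.

\begin{lemma}
\label{lemma-skew}
Let $\Sigma \subset \bP(E)$ be either $\Gr \subset \bP(W)$ or the Segre variety
$\bP^1 \times \bP^2 \subset \bP^5$. For every skew form $\beta$ on $E$ there is a point
$x \in \Sigma$ with $\beta(x, \hT_x\Sigma) = 0$.
\end{lemma}

\begin{proof}
The points in question are the zeros of the section $\beta(x,dx)$ of $\Omega^1_\Sigma(2)$.
The set of $\beta$ for which this section has a zero is Zariski closed. A nondegenerate zero persists
under small perturbations, so it is enough to find one $\beta$ with a nondegenerate zero.

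In the standard chart of $\Gr$ the Pl\"ucker coordinates include the six affine coordinates
$u_1,\dots,u_6$. A symplectic form in these six coordinates gives the $1$-form
$\sum_{j=1}^3 (u_{2j-1}\,du_{2j} - u_{2j}\,du_{2j-1})$.
In the standard chart of $\bP^1 \times \bP^2$ the Segre coordinates are $1,u,v,w,uv,uw$, and a
suitable $\beta$ gives the $1$-form
\begin{equation*}
d(uv) + (u\,dw - w\,du) + (v\,dw - w\,dv) = (v-w)\,du + (u-w)\,dv + (u+v)\,dw .
\end{equation*}
Both forms have a nondegenerate zero at the origin.
\end{proof}

\subsection{Cohomology}

The next lemma is a version in families of a comparison that goes back to~\cite[\S7]{BCP}
and~\cite{laterveer}.

\begin{lemma}
\label{lemma-cohomology}
There are isomorphisms of Hodge structures
$\rH^3(X_g,\bQ)(-4) \cong \rH^{11}(Q_g,\bQ)$, for $g \in U$,
which form an isomorphism of local systems on $U$.
\end{lemma}

\begin{proof}
All cohomology has rational coefficients. Let $O = (\Gr \times \Gr) \setminus Q_g$, and let
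$p \colon O \to \Gr$ be the first projection. The fiber $p^{-1}(x)$ is the complement in $\Gr$ of
the hyperplane section $D_x$ defined by $gx$.

If $x \in X_g$, then $D_x$ is a Schubert divisor and $p^{-1}(x) \cong \bA^6$.
If $x \notin X_g$, then $D_x$ is smooth. By~\cite[Lemma 7.2]{BCP} it has no odd cohomology and
even Betti numbers $1,1,2,2,1,1$, whereas those of $\Gr$ are $1,1,2,2,2,1,1$.
By the weak and hard Lefschetz theorems, $\rH^*(\Gr) \to \rH^*(D_x)$ is surjective.
Its kernel is spanned by the class of a point and by a class $\kappa \in \rH^8(\Gr)$ which is killed by
the hyperplane class, and which does not depend on $x$ or $g$.
Let $j$ be the inclusion of $\Gr \setminus X_g$ in $\Gr$. We conclude that the nonzero
higher direct images with compact support are
\begin{equation*}
\rR^{12}p_!\bQ = \bQ(-6), \qquad \rR^8p_!\bQ = j_!\bQ(-4),
\end{equation*}
the second identification being given by $\kappa$.
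The Leray spectral sequence, which respects mixed Hodge structures~\cite{saito}, yields an exact sequence
\begin{equation*}
0 \to \rH^4_c(\Gr \setminus X_g)(-4) \to \rH^{12}_c(O) \to \rH^0(\Gr)(-6).
\end{equation*}
Now take the parts of weight at most $11$. Since $\Gr$ has no odd cohomology, the three terms become
$\rH^3(X_g)(-4)$, $\rH^{11}(Q_g)$, and $0$.
The same construction applied to the universal families over $U$ gives a morphism of sheaves
on $U$ with these stalks.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Automorphisms arising from bilinear forms}
\label{section-automorphisms}

The goal of this section is Proposition~\ref{proposition-cosquare}, which is the main step
towards Theorem~\ref{theorem-birational}.

\subsection{Cosquares}
\label{subsection-cosquares}

We recall some classical linear algebra, see~\cite{wall}.
The \emph{cosquare} of an invertible matrix $\beta$ is $a = \beta^{-1}\beta^T$. It satisfies
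\begin{equation*}
\beta(y,x) = \beta(ax,y), \qquad a^T\beta a = \beta, \qquad \det a = 1.
\end{equation*}
It follows that the cosquare of $k^T \beta k$ is $k^{-1}ak$, and that
\begin{equation}
\label{equation-odd-power}
\text{the cosquare of } \beta a^j \text{ is } a^{1-2j}.
\end{equation}
Suppose that $a$ is diagonalizable. Then $\beta$ pairs the $\lambda$-eigenspace perfectly with the
$\lambda^{-1}$-eigenspace, and trivially with the other eigenspaces. It is symmetric on the
$1$-eigenspace and skew on the $(-1)$-eigenspace. Consequently the spectrum of $a$
determines $\beta$ up to congruence $\beta \mapsto k^T\beta k$.
For example, the cosquares of $c_1$ and $c_2$ are $d_1$ and $d_2$.

\subsection{Eigenvalue analysis}

\begin{proposition}
\label{proposition-cosquare}
Let $g \in U$, and let $\beta$ be either $g$ or an element of $H$. Suppose that the cosquare $a$
of $\beta$ lies in $H \cap g^{-1}Hg$, has order a power of $2$, and is not a scalar.
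Then we can write $a = \wedge^2 a_1$ and $gag^{-1} = \wedge^2 a_2$, where $a_1, a_2 \in \GL(V)$
are both conjugate to $d_1$ or both conjugate to $d_2$.
\end{proposition}

\begin{proof}
Let $V_1$ and $V_2$ be two copies of $V$. Identify $\wedge^2V_1$ with $W$ by the identity and
$\wedge^2V_2$ with $W$ by $g^{-1}$, and let $\Gr_i = \Gr(2,V_i)$, so that $X_g = \Gr_1 \cap \Gr_2$.
The operator $a$ is induced by some $a_i \in \GL(V_i)$, which is unique up to sign.
Let $n \geq 2$ be the order of $a$ in $\PGL(W)$, and put $u = a^{n/2}$.

\medskip \noindent
\textit{The eigenspaces of $u$.}
The operator $a_i^{n/2}$ is not scalar but has scalar square. It thus has two eigenspaces,
of dimensions $4,1$ or $3,2$. In both cases $u$ has two eigenspaces $W'$ and $W''$ of
dimensions $4$ and $6$, with opposite eigenvalues. As $u$ preserves $\beta$ and these dimensions differ,
$W'$ and $W''$ are orthogonal for $\beta$.

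In the case $4,1$ we have $\bP(W') \subset \Gr_i$. In the case $3,2$, let $V_i = A_i \oplus B_i$ be
the decomposition into eigenspaces, with $\dim A_i = 3$. Then
\begin{equation*}
W' = \wedge^2A_i \oplus \wedge^2B_i, \qquad W'' = A_i \otimes B_i,
\end{equation*}
and $\Gr_i \cap \bP(W')$ is the disjoint union of the plane $\Pi_i = \bP(\wedge^2A_i)$ and the point
$p_i = \bP(\wedge^2B_i)$. If the case $4,1$ occurred for some $i$, then $X_g$ would contain a plane,
contrary to~\eqref{equation-no-plane}. So we are in the case $3,2$ for both values of $i$.

\medskip \noindent
\textit{The fixed locus of $u$.}
If $x \in X_g$ is fixed by $u$, then $\hT_x\Gr_1$ and $\hT_x\Gr_2$ are $u$-invariant and span $W$.
Their intersections with $W'$ therefore span $W'$, and likewise for $W''$.
In particular the two Grassmannians cut out transverse subvarieties of $\bP(W')$, and also of $\bP(W'')$.

In $\bP(W') = \bP^3$ this means that $\ell = \Pi_1 \cap \Pi_2$ is a line, and that neither
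$p_1$ nor $p_2$ lies on $\Pi_1 \cup \Pi_2$.
In $\bP(W'') = \bP^5$ it means that $C = X_g \cap \bP(W'')$ is a transverse intersection of two
Segre cubic threefolds. This is a smooth curve of degree $9$, which is connected by the
theorem of Fulton and Hansen~\cite{FH}. Hence $C$ contains no line.

\medskip \noindent
\textit{The spectrum on $W'$.}
We claim that $\beta(p_1,p_1) \neq 0$. Suppose first that $\beta = g$.
We have $\hT_{p_1}\Gr = \bC p_1 \oplus W''$, and $W''$ is orthogonal to $p_1$. So if
$g(p_1,p_1)$ were zero, $Q_g$ would be singular at $(p_1,p_1)$, contradicting
Lemma~\ref{lemma-smooth}. Suppose next that $\beta = \wedge^2 b$. Then $\pm a_1$ is the cosquare of $b$,
so $a_1$ preserves $b$. For dimension reasons $b$ pairs $B_1$ perfectly with itself, and the claim
follows again.

The identity $\beta(p_1,p_1) = \beta(ap_1,p_1)$ now shows that $a$ acts on $p_1$ with eigenvalue $1$.
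Each of $p_1$ and $p_2$ maps isomorphically to both $W'/\wedge^2A_1$ and $W'/\wedge^2A_2$. Hence $a$ acts
trivially on these two quotients and on $p_2$. The restriction of $a$ to $W'$ is a cosquare and so has
determinant $1$. Its eigenvalues on the $2$-dimensional space underlying $\ell$ are therefore
$\lambda, \lambda^{-1}$ for some $\lambda$, and its spectrum on $\wedge^2A_i$ is
$1,\lambda,\lambda^{-1}$. Choose the sign of $a_i$ so that $\det(a_i|_{A_i}) = 1$. Then $a_i$ has spectrum
\begin{equation*}
1,\lambda,\lambda^{-1} \ \text{ on } A_i, \qquad \mu_i,\mu_i^{-1} \ \text{ on } B_i
\end{equation*}
for some $\mu_i$.

\medskip \noindent
\textit{The spectrum on $W''$.}
Since $u$ acts trivially on $p_1$, it acts by $1$ on $W'$ and by $-1$ on $W''$. Thus
$\lambda^{n/2} = 1$ and $\mu_i^{n/2} = -1$. As $n$ is a power of $2$, the order of $\mu_i$ is exactly $n$.
The trace of $a$ on $W''$ equals $(1+\lambda+\lambda^{-1})(\mu_i+\mu_i^{-1})$ for both $i$,
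and the first factor is nonzero because $\lambda$ does not have order $3$. So we may assume
$\mu_1 = \mu_2 = \mu$. We distinguish three cases.

Suppose $\lambda = 1$. If $n = 2$, then $a_1$ and $a_2$ are conjugate to $d_1$.
If $n \geq 4$, the $\mu$-eigenspace of $a$ is, for each $i$, the tensor product of $A_i$ with a line in
$B_i$. It gives a plane in $X_g$, contrary to~\eqref{equation-no-plane}.

Suppose $\lambda = -1$, so that $n \geq 4$. If $n = 4$, then $a_1$ and $a_2$ are conjugate to $d_2$.
If $n \geq 8$, the four numbers $\pm\mu^{\pm1}$ are distinct. The $(-\mu)$-eigenspace of $a$ is then,
for each $i$, the tensor product of a plane in $A_i$ with a line in $B_i$. It gives a line in $C$,
which is impossible.

Suppose finally that $\lambda^2 \neq 1$. Let $x \in \ell$ be the eigenvector with eigenvalue $\lambda$,
and let $P_i \subset A_i$ be the corresponding plane. The spectrum of $a_i$ on $P_i$ is $1,\lambda$,
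and $\hT_x\Gr_i \cap W'' = P_i \otimes B_i$. By transversality, $P_1 \otimes B_1$ surjects onto
$W''/(P_2 \otimes B_2) = (A_2/P_2) \otimes B_2$. Comparing eigenvalues, we find
\begin{equation*}
\lambda^{-1}\mu, \ \lambda^{-1}\mu^{-1} \in \{ \mu, \ \mu^{-1}, \ \lambda\mu, \ \lambda\mu^{-1} \}.
\end{equation*}
Because $\lambda^2 \neq 1$, this forces both $\mu^2$ and $\mu^{-2}$ to lie in $\{\lambda,\lambda^2\}$.
They have order $n/2$, while $\lambda^2$ has order at most $n/4$. Hence $\mu^2 = \lambda = \mu^{-2}$,
and so $\lambda^2 = 1$, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{theorem-birational}}
\label{section-birational}

Equations~\ref{form-1} and~\ref{form-4} imply $m^T \in HmH$, and the other three imply
$m^T \in Hm^{-1}H$. By~\eqref{equation-criterion}, each of them is sufficient for birationality.
In case~\ref{form-4} the cosquare of $m$ is $\wedge^2d_2$. In cases~\ref{form-3} and~\ref{form-5},
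$m$ commutes with the cosquare $\wedge^2d_j$ of $\wedge^2c_j$, where $j=1$ and $j=2$ respectively. So in
these three cases $H \cap m^{-1}Hm$ contains a non-scalar matrix, and $X_m$ has a nontrivial automorphism.

For the converse we treat the two double cosets in~\eqref{equation-criterion} in turn.

\subsection{The case $g^T \in HgH$}

Write $g^T = h_1gh_2$ and replace $g$ by $h_1g$. The cosquare $a$ of $g$ is now $h_2h_1^T \in H$.
From $a^Tga = g$ we get $a \in H \cap g^{-1}Hg$. By~\eqref{equation-finite} and $\det a = 1$, the order of $a$
is finite. By~\eqref{equation-odd-power}, replacing $g$ by $ga^j$ allows us to replace $a$ by any of its odd
powers. We may thus assume that the order of $a$ is a power of $2$.

If $a$ is a scalar, then $g$ is symmetric or skew. In the skew case, Lemma~\ref{lemma-skew} gives a point
$x \in \Gr$ such that $Q_g$ is singular at $(x,x)$, contradicting Lemma~\ref{lemma-smooth}.
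So~\ref{form-1} holds.

If $a$ is not a scalar, we apply Proposition~\ref{proposition-cosquare} with $\beta = g$.
After replacing $g$ by $h^Tgh$ for a suitable $h \in H$, we have $a = \wedge^2d_1$ or $a = \wedge^2d_2$.
The second possibility is~\ref{form-4}, so it remains to exclude the first.
Let $W'$ and $W''$ be the eigenspaces of $\wedge^2d_1$ for the eigenvalues $1$ and $-1$.
They are orthogonal for $g$, and $g$ is skew on $W''$. The intersection $\Sigma = \Gr \cap \bP(W'')$
is a Segre variety $\bP^1 \times \bP^2$. By Lemma~\ref{lemma-skew} there is a point $x \in \Sigma$ with
$g(x,\hT_x\Sigma) = 0$. As $\hT_x\Gr \subset \hT_x\Sigma \oplus W'$, the vector $x$ is orthogonal to
$\hT_x\Gr$ on both sides. Thus $Q_g$ is singular at $(x,x)$, which is again a contradiction.

\subsection{The case $g^T \in Hg^{-1}H$}

In this case there are $b_1, b_2 \in \GL(V)$ with
\begin{equation}
\label{equation-two-forms}
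g^T (\wedge^2 b_2)\, g = \wedge^2 b_1 .
\end{equation}
Let $a_i$ be the cosquare of $b_i$, and put $a = \wedge^2a_1$. Taking cosquares
in~\eqref{equation-two-forms} gives $gag^{-1} = \wedge^2a_2$. So $a \in H \cap g^{-1}Hg$, and as before $a$
has finite order. Replacing both $b_i$ by $b_ia_i^j$ preserves~\eqref{equation-two-forms}.
By~\eqref{equation-odd-power} we may therefore assume that the order of $a$ is a power of $2$.

If $a$ is a scalar, then so is each $a_i$. A scalar cosquare is $\pm1$, and $\det a_i = 1$, so $a_i = 1$.
Thus $b_1$ and $b_2$ are both congruent to the identity matrix.
If $a$ is not a scalar, we apply Proposition~\ref{proposition-cosquare} with $\beta = \wedge^2b_1$.
It shows that for $j = 1$ or $j = 2$, both $a_1$ and $a_2$ are conjugate to $\pm d_j$.
The signs are positive, since $\det a_i = \det d_j = 1$ and $\dim V$ is odd.
By~\S\ref{subsection-cosquares}, $b_1$ and $b_2$ are then both congruent to $c_j$.

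In all cases we can write $b_i = k_i^T c\, k_i$ with $k_i \in \GL(V)$ and $c \in \{I_5,c_1,c_2\}$.
The matrix $m = (\wedge^2k_2)\, g\, (\wedge^2k_1)^{-1}$ satisfies $m^T(\wedge^2c)\,m = \wedge^2c$,
which is~\ref{form-2}, \ref{form-3}, or~\ref{form-5}. This proves the theorem. \qed

\subsection{Proof of Corollary~\ref{corollary-codimension}}

The locus in question is the set of fixed points of the involution $X_g \mapsto Y_g$ of $N$.
It is closed because $N$ is separated, as observed in~\cite[\S6]{BCP}.

For each equation in Theorem~\ref{theorem-birational}, the table below gives the dimension of its space of
solutions and a group which acts on that space without changing the double coset.
In cases~\ref{form-1} and~\ref{form-4} the action is by congruence. In the other cases the group is the
square of the isometry group of $I_5$, $c_1$, or $c_2$, acting by left and right multiplication.
The dimensions follow from~\S\ref{subsection-cosquares}, since $\wedge^2d_1$ has eigenvalues $1,-1$ with
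multiplicities $4,6$, and $\wedge^2d_2$ has eigenvalues $1,-1,i,-i$ with multiplicities $2,2,3,3$.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c|c|c}
equation & dimension of solutions & group & difference of dimensions \\ \hline
\ref{form-1} & $55$ & $\GL(5)$ & $30$ \\
\ref{form-2} & $45$ & $\rO(5)^2$ & $25$ \\
\ref{form-3} & $6+21$ & $(\rO(3) \times \Sp(2))^2$ & $15$ \\
\ref{form-4} & $3+1+9$ & $\GL(2) \times \GL(1)^3$ & $6$ \\
\ref{form-5} & $1+3+9$ & $(\rO(1) \times \Sp(2) \times \GL(1))^2$ & $5$
\end{tabular}
\end{center}
By~\eqref{equation-finite}, the stabilizers of points of $U$ are finite. The last column is therefore an
upper bound for the dimension of the corresponding locus in $N$.

It remains to see that the bound $30$ is attained. By Lemma~\ref{lemma-symmetric}, the symmetric matrices in
$U$ form a nonempty irreducible variety of dimension $55$. Let $g$ be one of them, and let $\fh$ be the Lie
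algebra of $H$. The tangent space of $HgH$ at $g$ is $\fh g + g\fh$. A symmetric element
$\xi_1g + g\xi_2$ of it equals $\zeta^Tg + g\zeta$ with $\zeta = (\xi_1^T + \xi_2)/2 \in \fh$.
So a double coset in $U$ meets the symmetric matrices in dimension at most $25$. Every fiber of $U \to N$
consists of at most two double cosets, and hence the symmetric matrices have an image of dimension $30$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The monodromy group}
\label{section-monodromy}

Let $U'$ be the set of nonzero matrices $g$, invertible or not, for which $Q_g$ is smooth.
For $g \in U'$ put $\Lambda_g = \rH^{11}(Q_g,\bZ) = \rH_{11}(Q_g,\bZ)$. Let
$\Delta_g \subset \Lambda_g$ be the set of vanishing cycles, and let $\Gamma_g \subset \Sp(\Lambda_g)$ be the
image of $\pi_1(U',g)$. Our goal in this section is the following.

\begin{proposition}
\label{proposition-monodromy}
The group $\Gamma_g$ has finite index in $\Sp(\Lambda_g)$, and contains every isometry of $\Lambda_g$
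which preserves the set $\Delta_g$. In particular it contains $-1$.
\end{proposition}

\subsection{Vanishing lattices}

A \emph{unimodular skew vanishing lattice} is a lattice $\Lambda$ with a unimodular skew form, together
with a subset $\Delta$ satisfying three conditions: $\Delta$ generates $\Lambda$; it contains two elements
with intersection number $1$; and it is a single orbit of the group $\Gamma_\Delta$ generated by the
transvections along its elements. We use the following theorem of Janssen, in the form given
in~\cite{beauville}.

\begin{theorem}[{\cite{janssen}, \cite[Th\'eor\`eme 3]{beauville}}]
\label{theorem-janssen}
Let $(\Lambda,\Delta)$ be a unimodular skew vanishing lattice, and suppose that $\Delta$ contains six
elements whose intersection diagram is $E_6$. If the form on $\Lambda/2\Lambda$ has a quadratic refinement
$q$ with $q(\delta) = 1$ for all $\delta \in \Delta$, then $\Gamma_\Delta$ is the stabilizer of $q$ in
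$\Sp(\Lambda)$. Otherwise $\Gamma_\Delta = \Sp(\Lambda)$.
\end{theorem}

\subsection{An $E_6$ singularity}

\begin{lemma}
\label{lemma-E6}
There is a nonzero matrix $g$ such that $Q_g$ has an isolated singular point of type $E_6$.
\end{lemma}

\begin{proof}
The standard chart of $\Gr$ is the space $E$ of $2 \times 3$ matrices. On it, the sections of $\cO(1)$ are
spanned by the constants, the linear forms, and the three $2 \times 2$ minors. The sections of $\cO(1,1)$
on $E \times E$ are spanned by the products $F(x)G(y)$ of two such functions.

Let $K \subset E$ be the plane of matrices
\begin{equation*}
\begin{pmatrix} v & w & 0 \\ 0 & v & w \end{pmatrix}.
\end{equation*}
The minors $m_1,m_2,m_3$ restrict on $K$ to $v^2, vw, w^2$. Choose a linear form $l$ on $E$ which restricts
to $v$, and a quadratic form $r$ on $E$ whose radical is exactly $K$. Since $m_2|_K$ is nondegenerate,
$m_2 - r$ becomes nondegenerate after we multiply $r$ by a large constant. For $t \in \bC$ consider
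\begin{equation*}
f(x,y) = (m_2 - r)(x-y) + r(x+y) + m_1(x)\,l(y) + t\,m_3(x)\,m_3(y).
\end{equation*}
The first two terms add up to $m_2(x) + m_2(y)$ plus a bilinear form in $(x,y)$, so $f$ is a section of
$\cO(1,1)$. The radical of its quadratic part is $\{(x,x) \mid x \in K\}$, and the restriction of $f$ to
this radical is $v^3 + tw^4$. By the splitting lemma, the germ of $f$ at the origin is equivalent to the sum
of a nondegenerate quadratic form in ten variables and a function
\begin{equation*}
v^3 + tw^4 + R(v,w) + (\text{terms of degree at least } 5),
\end{equation*}
where $R$ is a quartic form that does not depend on $t$. For all but one value of $t$ the total
coefficient of $w^4$ is nonzero, and then the singularity is of type $E_6$.
\end{proof}

\subsection{Proof of Proposition~\ref{proposition-monodromy}}

The $Q_g$ are the hyperplane sections of the smooth $12$-fold $\Gr \times \Gr$, whose homology is torsion free
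and concentrated in even degrees. By the Lefschetz hyperplane theorem and Poincar\'e duality, $\Lambda_g$ is
free and unimodular. By the theory of Lefschetz pencils~\cite{lamotke}, the set $\Delta_g = -\Delta_g$
generates $\Lambda_g$, it is a single $\Gamma_g$-orbit up to sign, and $\Gamma_g$ is generated by the
transvections along its elements.

Let $f$ be the section of Lemma~\ref{lemma-E6}, with its $E_6$ point $o$. Choose a Lefschetz pencil spanned by
a section $f'$ close to $f$ and a section $h$ with $h(o) \neq 0$. On a Milnor ball around $o$, the function
$f'/h$ is a Morsification of $f/h$. It has a distinguished basis of vanishing cycles with intersection
diagram $E_6$, see~\cite{AGV}. The paths defining this basis can be chosen to avoid the remaining critical
values of the pencil. The six cycles are then vanishing cycles of the pencil, and so $\Delta_g$ contains an
$E_6$ configuration.

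In particular there are $\delta_1,\delta_2 \in \Delta_g$ with intersection number $1$. The corresponding
transvections generate a group which sends $\delta_1$ to $-\delta_1$, so $\Delta_g$ is a single orbit.
Thus Theorem~\ref{theorem-janssen} applies. If $\Gamma_g = \Sp(\Lambda_g)$ there is nothing more to prove.
Otherwise $\Gamma_g$ is the stabilizer of $q$, which has finite index. Since $\Delta_g$ generates
$\Lambda_g$, there is only one quadratic refinement with value $1$ on $\Delta_g$. An isometry preserving
$\Delta_g$ therefore preserves $q$, and lies in $\Gamma_g$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{theorem-transport}}
\label{section-transport}

By Lemma~\ref{lemma-smooth}, $U$ is the complement of a hypersurface in the connected manifold $U'$.
Hence $U$ is connected, it is preserved by transposition, and $\pi_1(U,g) \to \Gamma_g$ is surjective.

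Fix $g \in U$. The isomorphism $s \colon Q_g \to Q_{g^T}$ induces an isometry of Hodge structures
$s_* \colon \Lambda_g \to \Lambda_{g^T}$. It comes from an automorphism of $\Gr \times \Gr$ preserving
$\cO(1,1)$, so it takes Lefschetz pencils to Lefschetz pencils, and $s_*\Delta_g = \Delta_{g^T}$.
Choose any path in $U$ from $g$ to $g^T$, with parallel transport $P \colon \Lambda_g \to \Lambda_{g^T}$.
Then $P^{-1}s_*$ is an isometry of $\Lambda_g$ which preserves $\Delta_g$.
By Proposition~\ref{proposition-monodromy}, it is the monodromy of a loop in $U$. Composing this loop with
the chosen path, we obtain a path $\gamma$ from $g$ to $g^T$ whose parallel transport on $\Lambda_g$
is exactly $s_*$.

By Lemma~\ref{lemma-cohomology}, the parallel transport along $\gamma$ is an isomorphism of Hodge structures
$\rH^3(X_g,\bQ) \to \rH^3(X_{g^T},\bQ)$. Like any parallel transport in this family, it is defined over
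$\bZ$ and respects the cup product and the hyperplane class. The remaining rational cohomology is spanned by
powers of the hyperplane class, so the first assertion follows.

Now let $g$ be very general. Every Hodge endomorphism of $\rH^3(X_g,\bQ)$ commutes with a subgroup of finite
index in the monodromy group~\cite[Proposition 7.5]{deligne}. By Lemma~\ref{lemma-cohomology} and
Proposition~\ref{proposition-monodromy}, such a subgroup is Zariski dense in the symplectic group, so the
endomorphism is a scalar. There are therefore exactly two isomorphisms of polarized Hodge structures
$\rH^3(X_g,\bZ) \to \rH^3(Y_g,\bZ)$, and they differ by a sign. One of them is the parallel transport along
$\gamma$. The other is a parallel transport as well, because $-1 \in \Gamma_g$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{theorem-L}}
\label{section-L}

We find a second relation between $[X_g]$ and $[Y_g]$, and combine it with~\eqref{equation-L4}.
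For $v \in \bP(V)$ the subspace $v \wedge V \subset W$ has dimension $4$, and its projectivization lies in $\Gr$.
Consider the reduced incidence variety
\begin{equation*}
I_g = \{ (v,w,x) \in \bP(V) \times \bP(V) \times \Gr \mid x \in v \wedge V, \ g(x, w \wedge V) = 0 \}.
\end{equation*}

\begin{lemma}
\label{lemma-incidence}
We have $[I_g] = [I_{g^T}]$ and
$[I_g] = (1+\bL)\bigl([\Gr] + (\bL + \bL^2)[X_g]\bigr)$.
\end{lemma}

\begin{proof}
For $(v,w) \in \bP(V) \times \bP(V)$, restrict $g$ to a pairing
$(v \wedge V) \times (w \wedge V) \to \bC$. The fiber of $I_g$ over $(v,w)$ is the projectivization of the
left kernel of this pairing, and the fiber of $I_{g^T}$ over $(w,v)$ is the projectivization of its right
kernel. The pairing is given by a square matrix. So on each stratum of $\bP(V) \times \bP(V)$ where the rank
is constant, the two kernels are vector bundles of the same rank. This proves the first formula.

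For the second, project $I_g$ to $\Gr$. The fiber over $x$ is $\bP(P_x) \times \bP(K_x)$, where
$P_x \subset V$ is the plane corresponding to $x$, and $K_x \subset V$ is the kernel of $gx$ viewed as a skew
form on $V$. This kernel has dimension $3$ for $x \in X_g$ and dimension $1$ otherwise, and it forms a vector
bundle on each of the two strata. Therefore
\begin{equation*}
[I_g] = [\bP^1]\bigl([\Gr] - [X_g]\bigr) + [\bP^1][\bP^2][X_g],
\end{equation*}
as required.
\end{proof}

Put $\delta = [X_g] - [Y_g]$. Applying Lemma~\ref{lemma-incidence} to $g$ and to $g^T$, we get
$\bL(1+\bL)^2\delta = 0$. We also have $\bL^4\delta = 0$ by~\eqref{equation-L4}. The identity
\begin{equation*}
\bL = (1 - 2\bL + 3\bL^2)\cdot \bL(1+\bL)^2 - (4 + 3\bL)\cdot \bL^4
\end{equation*}
now gives $\bL\delta = 0$.

If $X_g$ and $Y_g$ are birational, then they are isomorphic and $\delta = 0$. Conversely, if $\delta = 0$,
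then they are stably birational by the theorem of Larsen and Lunts~\cite{LL}. Since they are not uniruled,
they are birational, as explained in~\cite[\S7]{BCP}. The last assertion of Theorem~\ref{theorem-L} thus
follows from Theorem~\ref{theorem-birational}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{99}

\bibitem{AGV}
V.~I. Arnold, S.~M. Gusein-Zade, and A.~N. Varchenko,
\emph{Singularities of differentiable maps, Vol.~II}, Birkh\"auser, 1988.

\bibitem{beauville}
A.~Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et
d'intersections compl\`etes}, Complex analysis and algebraic geometry (G\"ottingen, 1985),
Lecture Notes in Math. 1194, Springer, 1986, 8--18.

\bibitem{BCP}
L.~A. Borisov, A.~C\u{a}ld\u{a}raru, and A.~Perry,
\emph{Intersections of two Grassmannians in $\bP^9$},
J. Reine Angew. Math. \textbf{760} (2020), 133--162. Numbering as in arXiv:1707.00534.

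\bibitem{deligne}
P.~Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. \textbf{15} (1972), 206--226.

\bibitem{FH}
W.~Fulton and J.~Hansen, \emph{A connectedness theorem for projective varieties, with applications to
intersections and singularities of mappings}, Ann. of Math. \textbf{110} (1979), 159--166.

\bibitem{IMOU}
A.~Ito, M.~Miura, S.~Okawa, and K.~Ueda, \emph{The class of the affine line is a zero divisor in the
Grothendieck ring: via $G_2$-Grassmannians}, J. Algebraic Geom. \textbf{28} (2019), 245--250.

\bibitem{janssen}
W.~A.~M. Janssen, \emph{Skew-symmetric vanishing lattices and their monodromy groups},
Math. Ann. \textbf{266} (1983), 115--133.

\bibitem{JLX}
Q.~Jiang, N.~C. Leung, and Y.~Xie, \emph{Categorical Pl\"ucker formula and homological projective duality},
J. Eur. Math. Soc. \textbf{23} (2021), 1859--1898.

\bibitem{KR}
M.~Kapustka and M.~Rampazzo, \emph{Torelli problem for Calabi--Yau threefolds with GLSM description},
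Commun. Number Theory Phys. \textbf{13} (2019), 725--761.

\bibitem{KP}
A.~Kuznetsov and A.~Perry, \emph{Categorical joins}, J. Amer. Math. Soc. \textbf{34} (2021), 505--564.

\bibitem{KS}
A.~Kuznetsov and E.~Shinder, \emph{Grothendieck ring of varieties, D- and L-equivalence, and families of
quadrics}, Selecta Math. \textbf{24} (2018), 3475--3500.

\bibitem{lamotke}
K.~Lamotke, \emph{The topology of complex projective varieties after S.~Lefschetz},
Topology \textbf{20} (1981), 15--51.

\bibitem{LL}
M.~Larsen and V.~A. Lunts, \emph{Motivic measures and stable birational geometry},
Mosc. Math. J. \textbf{3} (2003), 85--95.

\bibitem{laterveer}
R.~Laterveer, \emph{On the motive of intersections of two Grassmannians in $\bP^9$}, arXiv:1808.08339.

\bibitem{LS}
H.-Y. Lin and E.~Shinder, \emph{Motivic invariants of birational maps},
Ann. of Math. \textbf{199} (2024), 445--478.

\bibitem{LST}
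K.~Liu, Y.~Shen, and A.~Todorov, \emph{A global Torelli theorem for Calabi--Yau manifolds}, arXiv:1112.1163.

\bibitem{manivel}
L.~Manivel, \emph{Double spinor Calabi--Yau varieties}, \'Epijournal G\'eom. Alg\'ebrique \textbf{3} (2019),
arXiv:1709.07736.

\bibitem{OR}
J.~C. Ottem and J.~V. Rennemo, \emph{A counterexample to the birational Torelli problem for Calabi--Yau
threefolds}, J. Lond. Math. Soc. \textbf{97} (2018), 427--440. Numbering as in arXiv:1706.09952.

\bibitem{rampazzo}
M.~Rampazzo, \emph{New counterexamples to the birational Torelli theorem for Calabi--Yau manifolds},
arXiv:2211.03702.

\bibitem{saito}
M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990), 221--333.

\bibitem{szendroi}
B.~Szendr\H{o}i, \emph{Calabi--Yau threefolds with a curve of singularities and counterexamples to the
Torelli problem}, Internat. J. Math. \textbf{11} (2000), 449--459.

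\bibitem{verbitsky}
M.~Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds},
Duke Math. J. \textbf{162} (2013), 2929--2986.

\bibitem{voisin}
C.~Voisin, \emph{A generic Torelli theorem for the quintic threefold}, New trends in algebraic geometry
(Warwick, 1996), Cambridge Univ. Press, 1999, 425--463.

\bibitem{wall}
G.~E. Wall, \emph{On the conjugacy classes in the unitary, symplectic and orthogonal groups},
J. Austral. Math. Soc. \textbf{3} (1963), 1--62.

\end{thebibliography}

\end{document}
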